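\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\newcommand{\bn}{\mathbf n}
\newcommand{\err}{\operatorname{err}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Replica symmetry breaking for spherical $p$-spin glasses\\ in finite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the glass phase of the spherical pure $p$-spin model survives when interactions have finite range. We place a copy of this model, with $M$ spins, at each vertex of the $d$-dimensional lattice and couple neighbouring copies by a weak random interaction. Let $d\geq3$, let $p\geq4$ be even, and take any temperature below the static temperature $T_s$. We prove that, for $M$ large but fixed, replica symmetry is broken in the thermodynamic limit. The overlap concentrates near two values, the weights of the states are close to Poisson--Dirichlet, there are infinitely many extremal Gibbs measures, and Langevin dynamics faces barriers of surface order. The proof is a Peierls argument for two replicas. It rests on an inequality that limits, for all contours at once, how much the disorder outside a contour reveals about the spins inside.
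\end{abstract}
\maketitle

\section{Introduction}

The spherical pure $p$-spin model is the standard mean-field model of a glass. Its phase diagram has three distinguished temperatures, $T_s<T_{sh}<T_{BBM}$, associated with replica symmetry breaking, shattering, and metastability. Below $T_s$ it has one step of replica symmetry breaking \cite{CS,Tal,Sub}. Ben Arous and Jagannath \cite{BAJ} established shattering and metastability in ranges of temperatures above $T_s$. See \cite{AMS,AES,Kim} for later progress.

Much of the interest in this phase diagram comes from the proposal of Kirkpatrick, Thirumalai, and Wolynes \cite{KTW} that it describes glasses in three dimensions. In their theory, nucleation destroys the mean-field states above $T_s$, while a true transition to an ideal glass remains at $T_s$; see also \cite{BB}. Whether such a phase exists for $p$-spin models of finite range has long been disputed. Moore and Drossel \cite{MD} and Yeo and Moore \cite{YM} argue that fluctuations destroy it. The Migdal--Kadanoff analysis of Angelini and Biroli \cite{AB} puts the lower critical dimension above four, even with many spins per site. Simulations are delicate, and their outcome depends on the model \cite{CBTT,TH}.

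The closest rigorous work is that of Franz and Toninelli \cite{FT1,FT2}. They showed that the free energy and the local overlap distribution approach their mean-field values as the interaction range tends to infinity. For related calculations in this limit see \cite{FM,FPR}. These results concern distances comparable to the range. They hold in every dimension, including one, and so do not give long-range order. We know of no published proof of a glass phase for a $p$-spin model of fixed, finite range. For the Edwards--Anderson model the corresponding problem is open; see \cite{Pei} for a recent account.

We prove here that the glass phase survives in every dimension $d\geq3$, for every even $p\geq4$ and at every $T<T_s$. Our model is a lattice of spherical $p$-spin glasses with weak nearest-neighbour couplings. The number of spins per site stays fixed as the volume grows.

The proof uses planting \cite{ACO,AMS}, that is, we study the disorder conditionally on a Gibbs sample. Below $T_s$ this conditional law is not a shifted Gaussian, but it is still strongly log-concave, because the free energy is convex in the disorder. (See \cite{Chen} for another use of this convexity.) Log-concavity turns the problem into one about random fields, to which we apply the Imry--Ma argument \cite{IM} with the coarse-graining of Fisher, Fr\"ohlich, and Spencer \cite{FFS}, in the spirit of Ding and Zhuang \cite{DZ}. The spins are continuous and the states have extensive thermal entropy, so they are not small perturbations of ground states. We use no expansion, and we need no information on the decay of correlations within a state.

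\section{Main results and discussion}

Let $\cS$ be the unit sphere of $\mathbb R^M$, with uniform probability measure $dx$. Fix an even $p\geq4$ and a temperature $T=1/\beta$, and put $b=\beta\sqrt M$. For a tensor $g$ with i.i.d.\ standard Gaussian entries, the \emph{single-site Gibbs measure} is
\[
\pi(dx)\propto\exp\big(b\ip{g}{x^{\otimes p}}\big)\,dx .
\]
Up to rescaling, this is the model of \cite{BAJ}. For $T<T_s$ its Parisi measure, in the limit $M\to\infty$, is $m\delta_0+(1-m)\delta_q$ with $m,q\in(0,1)$.

Let $V=(\Z/L\Z)^d$, where $L$ is a power of two, and let $N=L^d$. Fix a coupling strength $\kappa\in(0,1]$ and put $\lambda=\kappa b$. For $x\in\cS^V$ let
\begin{equation}\label{eq:H}
H(x)=b\sum_{v\in V}\ip{g_v}{x_v^{\otimes p}}+\sum_{e=uv}H_e(x),\qquad
H_e(x)=\lambda\ip{g_e}{x_u^{\otimes2}\otimes x_v^{\otimes2}} .
\end{equation}
The second sum is over nearest-neighbour edges, and all entries of all the tensors are i.i.d.\ standard Gaussians. The Gibbs measure is $\mu(dx)=Z^{-1}e^{H(x)}dx$, the temperature having been absorbed into $H$. We write $\PP$ for the joint law of the disorder $g$ and of independent samples $x,y,x^1,x^2,\dots$ from $\mu$. The \emph{overlap} is
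\[
R(x,y)=\frac1N\sum_{v\in V}\ip{x_v}{y_v}^p .
\]

\subsection{Replica symmetry breaking}
Let $\Pi_k$ be the relation on $\{1,\dots,k\}$ that links $i$ and $j$ when $R(x^i,x^j)>q^p/2$. For a partition $P$ of this set into blocks of sizes $n_1,\dots,n_j$, let
\[
\mathrm{PD}_m(P)=\frac{m^{j-1}(j-1)!}{(k-1)!}\prod_{i=1}^j\prod_{l=1}^{n_i-1}(l-m).
\]
This is the law of the partition formed by $k$ samples from Poisson--Dirichlet weights with parameter $m$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\geq3$, let $p\geq4$ be even, and let $T<T_s$ and $\epsilon>0$. There is a $\kappa_0>0$ such that for every $0<\kappa<\kappa_0$ and every $M\geq M_0(\kappa)$, the following hold as $L\to\infty$.
\begin{enumerate}
\item There is a $c>0$ such that, with probability tending to $1$ over $(g,x)$,
\[
\mu\big(y:\operatorname{dist}(R(x,y),\{0,q^p\})>\epsilon\big)\leq e^{-cL^{d-1}} .
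\]
\item For every $k\leq1/\epsilon$ and every partition $P$ of $\{1,\dots,k\}$,
\[
\limsup_{L\to\infty}\big|\PP(\Pi_k=P)-\mathrm{PD}_m(P)\big|\leq\epsilon .
\]
\end{enumerate}
\end{thm}

In particular, the overlap is near $0$ with probability close to $m$, and near $q^p$ with probability close to $1-m$. The order of limits is essential, since $M$ and $\kappa$ are fixed while $L\to\infty$. When $\kappa=0$, the law of large numbers makes $R$ converge to a constant. The theorem says that a weak coupling makes almost all sites agree on whether two replicas are in the same state.

For $T\geq T_s$, by contrast, $\E R(x,y)\leq\epsilon$ uniformly in $L$ when $\kappa$ is small and $M$ is large (Lemma~\ref{lem:mean}). Thus the overlap distribution changes form near the mean-field temperature $T_s$.

\subsection{Pure states}
The Hamiltonian \eqref{eq:H} also defines Gibbs measures on $\cS^{\Z^d}$ through the DLR equations. For fixed $M$ and $\kappa$ and large $T$ there is only one, by disagreement percolation \cite{BM}.

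\begin{thm}\label{thm:states}
Let $d\geq3$, let $p\geq4$ be even, and let $T<T_s$. If $\kappa>0$ is small enough and $M\geq M_0(\kappa)$, then almost surely there are infinitely many extremal Gibbs measures on $\cS^{\Z^d}$.
\end{thm}

These states do not come from a symmetry. The sign changes $x_v\mapsto-x_v$ are local symmetries of $H$, so they preserve every Gibbs measure.

\subsection{Metastability}
The spectral gap of Langevin dynamics on $\cS^V$ is, up to normalization,
$\mathrm{gap}_L=\inf_\psi\int|\nabla\psi|^2d\mu/\operatorname{Var}_\mu\psi$.

\begin{thm}\label{thm:gap}
Under the hypotheses of Theorem~\ref{thm:states}, there is a $c>0$ such that
$\PP(\mathrm{gap}_L\leq e^{-cL^{d-1}})\to1$ as $L\to\infty$.
\end{thm}

\subsection{Discussion: mean field versus finite range}
Let us describe the mechanism. Suppose that $x$ and $y$ are in the same local state just outside a region $A$, and in different states just inside. We show that the outer state is then, up to a small cost, the one the exterior would choose if it were cut off from $A$. So it can be read from the disorder outside $A$. An observer who knows this state can detect the whole signal that $x$ leaves in the couplings across $\partial A$.

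A conservation law forbids this. The information that the disorder carries about $x$ and the entropy of $x$ given the disorder add up to a constant. By translation invariance, each side of $\partial A$ receives half of the information in the boundary couplings, up to a sum of centred random fields over $A$. When $d\geq3$ these fields are negligible compared with $|\partial A|$, simultaneously for all relevant $A$. This is the flux inequality, Theorem~\ref{thm:flux}.

Our results have limits. We need weak coupling, we identify the overlaps and weights only up to $\epsilon$, and we do not prove uniqueness of the Gibbs measure for all $T>T_s$. The theory of \cite{KTW,BB} predicts that shattering and metastability give way to a finite correlation length there.

\begin{question}
Let $T_s<T<T_{BBM}$. Is the Gibbs measure on $\cS^{\Z^d}$ unique for small $\kappa$ and large $M$?
\end{question}

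The flux inequality holds for every $\kappa\leq1$. Weak coupling serves only to make interfaces sharp, and even $p$ is needed for Theorem~\ref{thm:PT}. The gap in the support of the Parisi measure is essential, so we say nothing about the Edwards--Anderson model.

\begin{question}
Does Theorem~\ref{thm:main} have an analogue for odd $p$, or for translation-invariant Kac interactions of large but finite range?
\end{question}

\section{The planted measure}\label{sec:planted}

We first fix some conventions. The constants $C,c>0$ depend only on $d,p,\beta$, and further dependence is shown by a subscript. Two small parameters $\eta$ and $\delta$ appear below. Parameters are chosen in the order $\eta,\delta,\kappa,M,L$, the first three small and the last two large. We write $\mu(x)$, $\mu(x_A)$, and $\mu(x_A\mid x_B)$ for densities with respect to the uniform probability measures. We write $\mu_A$ for the Gibbs measure that retains only the sites and edges inside $A$, and $\gamma$ for the law of $g$.

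The group $O(M)^V$ acts on the disorder and the spins, and it preserves $\PP$. For invariant quantities we may therefore take $x=\bn$, the configuration with all spins equal to one fixed unit vector. The disorder then has law
\[
\nu=f\gamma,\qquad f(g)=\mu(\bn)=e^{H(\bn)}/Z .
\]
We pass between the two descriptions freely. Since $H(\bn)$ is linear and $\log Z$ is convex in $g$, the function $f$ is log-concave. Hence $\nu$ has the following properties, and so does the conditional law of any group of coordinates given the others.
\begin{enumerate}
\item[(P1)] If $G$ is $\Lambda$-Lipschitz, then $\operatorname{Var}G\leq\Lambda^2$ and $\nu(|G-\E G|>t)\leq2e^{-t^2/2\Lambda^2}$ \cite{BL}.
\item[(P2)] If $G$ is convex, then $\E_\nu G(g)\leq\E_\gamma G(g+\E_\nu g)$. This is Harg\'e's inequality \cite{Har}.
\item[(P3)] $\E_\nu g=\E_\nu\nabla\log f$, by integration by parts.
\end{enumerate}

We also use the following standard property of likelihood ratios.

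\begin{lem}\label{lem:LR}
Order a set of sites, and let $(\cG_v)$ be a filtration such that $x_v$ is $\cG_{v'}$-measurable whenever $v'$ comes after $v$. Let $p_v$ be the conditional density of $x_v$ given $\cG_v$, and let $p_v'$ be any $\cG_v$-measurable probability density. Then for every deterministic subset $Y$,
\[
\E\prod_{v\in Y}p_v'(x_v)/p_v(x_v)\leq1 .
\]
\end{lem}
\begin{proof}
Each factor has conditional mean at most $1$ given $\cG_v$. Integrate them out starting from the last.
\end{proof}

\section{Local overlaps}

In this section we show that, at weak coupling, overlaps at individual sites behave as in the mean-field model.

We recall from \cite{CS,Tal} that the single-site free energy converges to a differentiable limit $F(\beta)$ with $F'(\beta)=\beta(1-(1-m)q^p)$, where $m=1$ for $T\geq T_s$. For $T<T_s$, the number $t=mq/(1-q)$ solves $\int_0^1\frac{1-s}{1+ts}\,ds=1/p$. This integral decreases in $t$ and exceeds $1/4$ at $t=4$. Since $p\geq4$,
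\begin{equation}\label{eq:mq}
mq>4(1-q)\qquad\text{and}\qquad q>4/5 .
\end{equation}

Let $T<T_s$. For $x,y\in\cS$ put $\phi(x)=x^{\otimes2}$ and $\rho(x,y)=\ip{\phi(x)}{\phi(y)}=\ip xy^2$. Write $x\sim y$ if $\rho(x,y)\geq q^2/2$. Panchenko and Talagrand \cite{PT} proved that two replicas constrained to an overlap outside $\{0,\pm q\}$ have free energy strictly below $2F(\beta)$. We recall the reason in Appendix~\ref{app}. By Gaussian concentration, their result takes the following form.

\begin{thm}\label{thm:PT}
For every $\delta>0$ there is a $c_\delta>0$ such that, for $M$ large,
\[
\E\pi^{\otimes2}\big(|\rho(x,y)-q^2\mathbf 1_{x\sim y}|>\delta\big)\leq e^{-c_\delta M}.
\]
\end{thm}

Let $\bar\phi(x)$ be the mean of $\phi$ under $\pi(\cdot\mid\,\sim x)$, and let $w(x)=\bar\phi(x)/|\bar\phi(x)|$. This unit vector labels the state containing $x$. Define
\begin{align*}
\err(x,y)={}&|\rho(x,y)-q^2\mathbf 1_{x\sim y}|+|\ip{w(x)}{\phi(y)}-q\mathbf 1_{x\sim y}|\\
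&+|\ip{w(x)}{\phi(x)}-q|+|w(x)-w(y)|\mathbf 1_{x\sim y},
\end{align*}
so that $0\leq\err\leq5$.

\begin{lem}\label{lem:site}
For every $\delta>0$ there is a $c_\delta>0$ such that $\E\pi^{\otimes2}(\err>\delta)\leq e^{-c_\delta M}$ for $M$ large.
\end{lem}
\begin{proof}
Integration by parts and convexity give $\E\pi^{\otimes2}(\ip xy^p)\to(1-m)q^p$. By Theorem~\ref{thm:PT}, it follows that $\E\pi^{\otimes2}(x\sim y)\to1-m$. Thus $\pi(\sim x)\geq c$ with probability at least $c$. Under the planted law of one site, $\log\pi(\sim x)$ is $2b$-Lipschitz. By (P1), for each $\tau>0$, we have $\pi(\sim x)\geq e^{-\tau M}$ outside an event of exponentially small probability.

Draw $x,y$ from $\pi$. Then draw $x',x''$ from $\pi(\cdot\mid\,\sim x)$ and $y',y''$ from $\pi(\cdot\mid\,\sim y)$. Outside the exceptional events, these six points have density at most $e^{4\tau M}$ with respect to $\pi^{\otimes6}$. Fix a small $\delta'$ and take $\tau=c_{\delta'}/8$. By Theorem~\ref{thm:PT}, with exponentially high probability all pairwise values of $\rho$ lie within $\delta'$ of $\{0,q^2\}$. On this event $\sim$ is transitive. Indeed, two unit vectors whose inner products with a third have squares at least $q^2-\delta'$ have an inner product of modulus at least $2(q^2-\delta')-1>1/4$.

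Now average over the primed points and use Markov's inequality. With exponentially high probability, $|\bar\phi(x)|^2$, $|\bar\phi(y)|^2$, and $\ip{\bar\phi(x)}{\phi(x)}$ are within $2\delta'$ of $q^2$. Likewise $\ip{\bar\phi(x)}{\phi(y)}$ and $\ip{\bar\phi(x)}{\bar\phi(y)}$ are within $2\delta'$ of $q^2\mathbf 1_{x\sim y}$. This gives $\err\leq C\sqrt{\delta'}$.
\end{proof}

On the lattice, $w(x_v)$ and $\err(x_v,y_v)$ are defined using the single-site measure $\pi_v$ of the tensor $g_v$. Let $\|H_e\|=\sup|H_e|$. Dudley's bound and Gaussian concentration give
\begin{equation}\label{eq:edge}
\E e^{4\|H_e\|}\leq e^{C\kappa M}.
\end{equation}

\begin{lem}\label{lem:local}
For every $\delta>0$ there is a $c_\delta>0$ such that the following holds for $\kappa$ small and $M$ large. Let $W\subset V$, and let $(H_e'')$ be an independent copy of $(H_e)$. Consider a random probability measure on $\cS^W$ whose density with respect to $\bigotimes_{v\in W}\pi_v$ is at most
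\[
\exp\Big(2\sum_{e\cap W\neq\emptyset}\big(\|H_e\|+\|H''_e\|\big)\Big).
\]
The marginal of $\mu$ is an example. Let $x,y$ be two samples from it, and let $X=\sum_{v\in W}\err(x_v,y_v)$. Then $\E X\leq2\delta|W|$. Moreover $X$, and every conditional expectation of $X$, exceeds $3\delta|W|$ with probability at most $e^{-c_\delta M|W|}$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:site}, there is a $t=t_\delta>0$ with $\E\pi^{\otimes2}(e^{tM\err})\leq2e^{t\delta M}$. Independence and \eqref{eq:edge} give
\[
\E e^{tMX}\leq\big(2e^{t\delta M+C\kappa M}\big)^{|W|}\leq e^{2t\delta M|W|}.
\]
Apply the inequalities of Jensen and Markov.
\end{proof}

Two constants will govern the cost of an interface. Let
\begin{equation}\label{eq:a}
a=\E\ip{g_e}{\phi(x_u)\otimes\phi(x_v)},\qquad\bar a=\frac{a-\lambda(1-q^2)}{q}.
\end{equation}
By symmetry these do not depend on the edge $e=uv$. By (P3), $a=\lambda(1-\E\rho(x_u,y_u)\rho(x_v,y_v))$, which lies in $[0,\lambda]$.

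\begin{lem}\label{lem:mean}
Let $T>0$ and $\delta>0$. For $\kappa$ small and $M$ large, uniformly in $L$,
\[
|\E R(x,y)-(1-m)q^p|\leq\delta .
\]
If $T<T_s$, then also $\bar a\geq0$ and $\frac12\bar a^2-\frac14a^2\geq c\lambda^2$.
\end{lem}
\begin{proof}
Regard $(NM)^{-1}\E\log Z$ as a function of the inverse temperature in the on-site terms, with $\lambda$ fixed. It is convex, and by \eqref{eq:edge} it is within $C\kappa$ of the single-site free energy. Its derivative at $\beta$ is $\beta(1-\E R)$. The first claim follows from the differentiability of $F$.

For $T<T_s$, Lemma~\ref{lem:local} now gives $\PP(x_v\sim y_v)=1-m+O(\delta)$. Hence
\[
a\geq\lambda\big(1-\E\rho(x_v,y_v)^2\big)\geq\lambda\big(1-(1-m)q^4-C\delta\big).
\]
The quantity $\sqrt2\,\bar a-a$ increases with $a$. At $a=\lambda(1-(1-m)q^4)$ it equals
\[
\lambda\big[mq^3(\sqrt2-q)-(1-q^2)(1+q^2-\sqrt2q)\big]
\geq\lambda(1-q)\big[4q^2(\sqrt2-q)-(1+q)(1+q^2-\sqrt2q)\big],
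\]
by \eqref{eq:mq}. For $q\in[4/5,1]$, the first term in the last bracket exceeds $1.5$ and the second is less than $1.2$. So $\sqrt2\,\bar a-a\geq c\lambda$ once $\delta$ is small, and the second claim follows.
\end{proof}

\section{Contours}

We now introduce the families of sets to which the Peierls argument is applied, and coarse-grain them as in \cite{FFS}. For $A\subset V$, let $\partial A$ be the set of edges $e=(u,v)$ with $u\notin A$ and $v\in A$. We always name the endpoints in this order. The side of a cube is its number of points per side.

Let $h\leq L/4$ and $n$ be powers of two with
\begin{equation}\label{eq:n}
n\geq\eta N\big(h^{-3/2}+L^{-1}\big).
\end{equation}
Let $\cA=\cA(h,n)$ consist of the sets $A$ with $n\leq|\partial A|<2n$ such that no connected component of $A$ or of $A^c$ fits in a cube of side less than $h$.

For $z\in V$ and a power of two $\ell\leq L$, consider the dyadic grid of side $\ell$ translated by $z$. Let $A_\ell^z$ be the union of the cubes of this grid that are at least half filled by $A$, and put $A^z_{2L}=\emptyset$. We call $A_\ell^z\setminus A^z_{2\ell}$ and $A^z_{2\ell}\setminus A^z_\ell$ the \emph{increments} of $A$ at scale $\ell$. Since $A_1^z=A$, the indicator of $A$ is a signed sum of the indicators of its increments. Put $\alpha=1/(4d)$.

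\begin{lem}\label{lem:geom}
There is a $C_\eta$ such that the following holds with $\cN_\ell=C_\eta n\ell^{1-d+\alpha}$. For each $z$ and $\ell\leq L$, the set $A_\ell^z$ takes at most $e^{\cN_\ell}$ values as $A$ ranges over $\cA$. Each increment at scale $\ell$ is a union of at most $C_\eta n\ell^{1-d}$ grid cubes of side $\ell$. Finally, $\cN_\ell\geq L^\alpha$.
\end{lem}
\begin{proof}
The isoperimetric inequality in a cube gives $|A\triangle A^z_\ell|\leq C\ell n$. Together with $N\leq Ln/\eta$, this proves the second claim. The last claim follows from $n\geq\eta L^{d-1}$.

If exactly one of two adjacent cubes lies in $A_\ell^z$, then by isoperimetry their union contains at least $c\ell^{d-1}$ edges of $\partial A$. So $A_\ell^z$ has at most $Cn/k$ boundary faces, where $k=\ell^{d-1}$. These faces lie within distance $2\ell$ of $\partial A$, and they determine $A_\ell^z$ up to complementation.

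If $k\geq\sqrt h$, we choose the faces among $dN\leq C_\eta nk^3$ candidates. This can be done in at most $\exp(C_\eta(n/k)\log2k)$ ways.

Suppose now that $k<\sqrt h$. Call two edges of $\partial A$ adjacent if they lie on a common unit square, and let $\Gamma$ be a connected component for this relation. Every unit square contains an even number of edges of $\Gamma$. If $\Gamma$ fitted in a cube of side less than $h$, it would therefore be the edge boundary of a nonempty subset of that cube. This subset would be a union of components of $A$ and $A^c$, which is excluded. So $|\Gamma|\geq ch$, and there are at most $Cn/h$ components.

Choose a root vertex in each component. Since $N\leq h^{3/2}n/\eta$, there are at most $e^{C_\eta n/\sqrt h}\leq e^{C_\eta n/k}$ choices. The grid cubes of side $k$ that meet $\partial A$ number at most $Cn/k$, and they form connected families containing the roots. So there are at most $e^{Cn/k}$ choices for them. The faces are then chosen among $Cnk^{d-1}$ candidates, and we obtain the same bound as before.
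\end{proof}

In particular, $|\cA|\leq e^{\cN_1}$, and there are at most $2e^{2\cN_\ell}$ possible increments at scale $\ell$ for each $z$. We say that a bound holds \emph{uniformly} if it holds for all $A\in\cA$ simultaneously, outside an event of probability $O(e^{-L^\alpha/2})$. For this it suffices that it fail with probability $O(e^{-2\cN_1})$ for each fixed $A$.

\section{The flux inequality}

This section contains the main estimate. We work under $\nu$, so that $x=\bn$. A \emph{test} for $A$ is a function $\Psi(g)\geq0$ with the following three properties.
\begin{itemize}
\item It depends only on the tensors of the sites and edges in $A^c$, and on the linear forms $\ip{g_e}{\,\cdot\otimes\phi(x_v)}$ for $e=(u,v)\in\partial A$.
\item It is invariant under the action of $O(M)^{A^c}$ on $g$.
\item It satisfies $\E_\gamma\Psi\leq1$.
\end{itemize}
Informally, $\Psi$ is a likelihood ratio available to an observer outside $A$ who is given $x_A$ but not $x_{A^c}$.

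\begin{thm}\label{thm:flux}
Let $d\geq3$, and let $\Psi_A$ be a test for each $A\in\cA$. Then, uniformly,
\[
\log\Psi_A\leq\tfrac14a^2|\partial A|+C_\eta M^{1-\alpha}n .
\]
\end{thm}

The point is that there is no term proportional to $|A|$. We obtain this by writing both the information and the entropy as sums of local densities. Their means are $-s$ and $s$ respectively, where
\[
s=-N^{-1}\E\log\mu(x).
\]

\subsection{The information density}
Split the space of disorders into orthogonal \emph{pieces}. Each site gives one piece. Each edge $e=uv$ gives four, obtained by splitting each of its two tensor factors into the parts parallel and perpendicular to $\phi(x_u)$ and $\phi(x_v)$ respectively. We denote these by $\parallel\parallel$, $\parallel_u\perp_v$, $\perp_u\parallel_v$, and $\perp\perp$. The piece $\parallel\parallel$ is the single coordinate whose mean is $a$.

We use F\"ollmer's representation of $\nu$ \cite{Fol,Leh}. Let $(X_t)_{t\leq1}$ be a standard Brownian motion in the space of disorders under a measure $\mathbb W$. Extend the planted law by setting $d\PP=f(X_1)\,d\mathbb W$ and $g=X_1$. Let $f_t(\cdot)=\E_\gamma f(\cdot+\sqrt{1-t}\,g)$ and $\chi_t=\nabla\log f_t(X_t)$. For each piece $i$, let
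\[
\iota_i=\int_0^1\chi_{t,i}\cdot dX_{t,i}-\frac12\int_0^1|\chi_{t,i}|^2\,dt .
\]
It\^o's formula gives $\sum_i\iota_i=\log f(g)$. The vector $\chi_t$ is an average of values of $\nabla\log f$, so $|\chi_{t,i}|\leq2b$. Also $\E\chi_t=\E_\nu g$ by (P3). Under $\PP$, the process $\tilde X_t=X_t-\int_0^t\chi_r\,dr$ is a Brownian motion, and
\begin{equation}\label{eq:iota}
\iota_i=\int_0^1\chi_{t,i}\cdot d\tilde X_{t,i}+\frac12\int_0^1|\chi_{t,i}|^2\,dt .
\end{equation}
Below, $\|\cdot\|_{\psi_2}$ is the sub-Gaussian norm.

\begin{lem}\label{lem:info}
For all real weights $(\omega_i)$, we have $\|\sum_i\omega_i(\iota_i-\E\iota_i)\|_{\psi_2}\leq Cb|\omega|$. Moreover $\E\iota_i\geq0$ for every piece, and $\E\iota_e^{\parallel\parallel}\leq\frac12a^2+Cb$.
\end{lem}
\begin{proof}
Fix $t\in(0,1)$ and let $U=-\log f_t$. This function is convex by Pr\'ekopa's theorem, and $\nabla^2U\leq(1-t)^{-1}$ as for any Gaussian convolution. The density of $X_t$ is proportional to $e^{-W}$, where $W=U+|\cdot|^2/2t$. The two bounds on $\nabla^2U$ imply
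\[
\frac{W(\xi)+W(\xi')}2-W\Big(\frac{\xi+\xi'}2\Big)\geq\frac{1-t}8\,|\nabla U(\xi)-\nabla U(\xi')|^2 .
\]
Let $\psi$ be $\Lambda$-Lipschitz on the range of $-\nabla U$. As in \cite{BL}, apply the Pr\'ekopa--Leindler inequality to the two functions $e^{\pm r\psi(-\nabla U)-W}$. This gives $\E e^{r\psi(\chi_t)}\,\E e^{-r\psi(\chi_t)}\leq e^{r^2\Lambda^2/(1-t)}$ for every $r$. By Jensen's inequality,
\begin{equation}\label{eq:drift}
\|\psi(\chi_t)-\E\psi(\chi_t)\|_{\psi_2}\leq C\Lambda(1-t)^{-1/2}.
\end{equation}

Take $\psi(\chi)=\sum_i\omega_i|\chi_i|^2$, for which $\Lambda\leq4b|\omega|$, and integrate \eqref{eq:drift} in $t$. This controls the contribution of the second term in \eqref{eq:iota}. The first term contributes a martingale with quadratic variation at most $4b^2|\omega|^2$. This proves the first claim.

The second claim is clear from \eqref{eq:iota}. For the third, the coordinate $\parallel\parallel$ of $\chi_t$ has mean $a$. Its standard deviation is at most $2b$, and by \eqref{eq:drift} it is also at most $C(1-t)^{-1/2}$. So its variance is at most $Cb(1-t)^{-1/2}$, which is integrable.
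\end{proof}

\subsection{The entropy density}
Put $\Sigma(A)=-\log\mu(x_A)$. We next bound this from below, without using any decay of correlations.

\begin{lem}\label{lem:entropy}
Uniformly, $\Sigma(A)\geq s|A|-C_\eta M^{1-\alpha}n$.
\end{lem}
\begin{proof}
Order $V$ so that every dyadic cube is an interval, and so that dyadic cubes of equal side are ordered in the same way. Let $\prec$ be the translate of this order by $z$. Put
\[
\theta^z_v=-\log\mu(x_v\mid x_{\prec v}),\qquad\theta_v=\frac1N\sum_{z\in V}\theta_v^z ,
\]
and write $\theta(Y)=\sum_{v\in Y}\theta_v$, and similarly for other fields. By translation invariance and the chain rule, $\E\theta_v=s$.

Apply Lemma~\ref{lem:LR} with $\cG_v=\sigma(g,x_{\prec v})$ and $p'_v=\mu(\cdot\mid x_{A\cap\{\prec v\}})$. This gives $\E e^{\theta^z(A)-\Sigma(A)}\leq1$. By Jensen's inequality the same holds for $\theta$. So $\Sigma(A)\geq\theta(A)-2\cN_1$ uniformly, and it remains to show that, uniformly,
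\begin{equation}\label{eq:theta}
|\theta(A)-s|A||\leq C_\eta M^{1-\alpha}n .
\end{equation}

\emph{Step 1: local bounds.} Fix $z$ and a scale $\ell$. Let $k$ be the least power of two that is at least $M^\alpha\ell^{1+\alpha}$, or let $k=L$ if this is smaller. For $v$ in a cube $Q$ of the translated grid of side $k$, let
\[
\theta_v^+=-\log\mu_Q(x_v\mid x_{Q\cap\{\prec v\}}),\qquad
\theta_v^-=-\log\mu(x_v\mid x_{\prec v},x_{Q^c}).
\]
If $k=L$, both equal $\theta_v^z$. We claim that for every deterministic $Y$,
\begin{equation}\label{eq:sandwich}
\E e^{\theta^z(Y)-\theta^+(Y)}\leq1,\qquad\E e^{(\theta^-(Y)-\theta^z(Y))/2}\leq1 .
\end{equation}
The first bound is Lemma~\ref{lem:LR} with the same filtration as above. For the second, colour the cubes $Q$ like a checkerboard, and let $U$ be the union of those of one colour. For $v\in U$, take $\cG_v=\sigma(g,x_{U^c},x_{\prec v})$. The Markov property gives $p_v(x_v)=e^{-\theta_v^-}$, so Lemma~\ref{lem:LR} applies to $Y\cap U$ with $p_v'=\mu(\cdot\mid x_{\prec v})$. The Cauchy--Schwarz inequality combines the two colours.

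In particular, $\E\theta^-_v\leq\E\theta_v^z\leq\E\theta_v^+$. Let $\Delta_v^z=\E(\theta_v^+-\theta_v^-)\geq0$. By the chain rule and \eqref{eq:edge},
\begin{equation}\label{eq:Delta}
\Delta^z(Q)=\E\log\frac{\mu(x_Q\mid x_{Q^c})}{\mu_Q(x_Q)}\leq2\sum_{e\in\partial Q}\E\|H_e\|\leq CMk^{d-1}.
\end{equation}

\emph{Step 2: fluctuations.} A grid cube of side $\ell$ in $Q$ is an interval of the order. So the sum of $\theta^\pm$ over it telescopes to a difference of two logarithms of partition functions. This difference depends only on the tensors of sites and edges touching $Q$, and its gradient in each of them has norm at most $Cb$.

Let $Y$ be a possible increment at scale $\ell$, with $j_Q\leq(k/\ell)^d$ cubes in $Q$. Then
\[
|\nabla\theta^\pm(Y)|^2\leq Cb^2k^d\sum_Qj_Q^2\leq C_\eta b^2k^d(k/\ell)^d\,n\ell^{1-d}.
\]
Apply (P1), \eqref{eq:sandwich}, and a union bound over $Y$. Outside an event of probability $Ce^{-\cN_\ell}$, all such $Y$ satisfy
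\begin{align*}
|\theta^z(Y)-\E\theta^z(Y)|
&\leq\Delta^z(Y)+C\cN_\ell+C_\eta b\,k^d\ell^{-d/2}\big(n\ell^{1-d}\cN_\ell\big)^{1/2}\\
&\leq\Delta^z(Y)+C_\eta M^{3/4}n\,\ell^{5/4-d/2+\alpha/2}.
\end{align*}
The exponent of $\ell$ is negative because $d\geq3$. Since $\cN_\ell\geq L^\alpha$, we may take a union bound over all $z$ and $\ell$.

\emph{Step 3: averaging over the grid.} Fix $A$ and a scale $\ell$ with $k<L$. Let $z$ be uniform on $V$, and condition on $z$ modulo $2\ell$. This determines the increments $Y$ of $A$ at scale $\ell$. Each is covered by $C_\eta n\ell^{1-d}$ grid cubes of side $2\ell$, and each of these cubes has a uniformly random position within its cube $Q$. By \eqref{eq:Delta}, the average of $\Delta^z(Y)$ is at most
\[
C_\eta n\ell^{1-d}\,(2\ell/k)^d\,Mk^{d-1}\leq C_\eta M^{1-\alpha}n\ell^{-\alpha}.
\]
When $k=L$ we have $\Delta^z=0$. Now sum the bound of Step 2 over the increments of $A$, and average over $z$. This proves \eqref{eq:theta}.
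\end{proof}

\subsection{Proof of Theorem~\ref{thm:flux}}
Fix $A$ and let $B=A^c$. Let $J$ consist of all pieces of the sites and edges in $A$, together with the pieces $\parallel_u\perp_v$ and $\perp\perp$ of each $(u,v)\in\partial A$. Put $\iota(J)=\sum_{i\in J}\iota_i$.

Both $\Psi_A$ and $\mu(x_B\mid x_A)$ depend only on pieces outside $J$. Averaging over $O(M)^B$ integrates out $x_B$, so
\[
\E_\gamma[\Psi_A\,\mu(x_B\mid x_A)]=\E_\gamma\Psi_A\leq1 .
\]
By Girsanov's theorem, $e^{\iota(J)}\mathbb W$ is a probability measure under which the pieces outside $J$ remain standard Brownian motions. Since $f=\mu(x_A)\mu(x_B\mid x_A)$, we obtain
\[
\E\big[\Psi_Ae^{\iota(J)+\Sigma(A)}\big]=\E_{\mathbb W}\big[\Psi_A\,\mu(x_B\mid x_A)\,e^{\iota(J)}\big]\leq1 .
\]
Hence, uniformly,
\begin{equation}\label{eq:test}
\log\Psi_A\leq-\iota(J)-\Sigma(A)+2\cN_1 .
\end{equation}

Assign to each vertex $v$ the quantity
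\[
\hat\iota_v=\iota_v+\sum_{e=uv}\Big(\iota_e^{\parallel_u\perp_v}+\tfrac12\iota_e^{\parallel\parallel}+\tfrac12\iota_e^{\perp\perp}\Big),
\]
where $\iota_v$ belongs to the piece of the site $v$. These sum to $\log f$, so $\E\hat\iota_v=-s$ by translation invariance. Moreover,
\[
\iota(J)=\hat\iota(A)+\frac12\sum_{e\in\partial A}\big(\iota_e^{\perp\perp}-\iota_e^{\parallel\parallel}\big).
\]
By Lemma~\ref{lem:info} and a union bound, the last term is uniformly at least $-\frac14a^2|\partial A|-C_\eta bn$. By Lemmas~\ref{lem:info} and~\ref{lem:geom}, outside an event of probability $Ce^{-\cN_\ell}$, every increment $Y$ at scale $\ell$ with $z=0$ satisfies
\[
|\hat\iota(Y)+s|Y||\leq C_\eta b\sqrt{\ell n\,\cN_\ell}\leq C_\eta bn\,\ell^{1-d/2+\alpha/2}.
\]
This is summable over the scales, so $\hat\iota(A)\geq-s|A|-C_\eta bn$ uniformly. Insert these bounds and Lemma~\ref{lem:entropy} into \eqref{eq:test}. The terms $s|A|$ cancel, and the theorem follows.\qed

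\section{The Peierls estimate}

From now on $T<T_s$. Given $x$, the event that $A$ is a contour for a second replica is
\[
\cY_A=\{y:\ y_u\sim x_u\text{ and }y_v\not\sim x_v\text{ for all }(u,v)\in\partial A\}.
\]
The aim of this section is the following bound.

\begin{prop}\label{prop:peierls}
For $\kappa$ small and $M$ large, we have $\mu(\cY_A)\leq e^{-c\lambda^2n}$ uniformly.
\end{prop}

Fix $A$ and put $B=A^c$. All sums over $e=(u,v)$ in this section range over $\partial A$. Let
\begin{align*}
\cO&=\Big\{y_B:\ y_u\sim x_u\text{ for all }e,\ \ \sum_e\err(x_u,y_u)\leq24d\delta n\Big\},\\
\cI&=\Big\{y_A:\ \sum_e\rho(x_v,y_v)\leq24d\delta n\Big\}.
\end{align*}
Apply Lemma~\ref{lem:local} to the endpoints of $\partial A$, and then Markov's inequality. This shows that, uniformly,
\begin{equation}\label{eq:defect}
\mu\big(\cY_A\setminus(\cO\times\cI)\big)\leq e^{-c_\delta Mn}.
\end{equation}
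It remains to bound $\mu(\cO\times\cI)$, and we may assume that $\mu_B(\cO)>0$.

We work under $\nu$. Let $\cG$ be generated by all tensors other than those of $\partial A$. Then $\cO$, $\cI$, $\mu_A$, and $\mu_B$ are $\cG$-measurable. By (P3), with $y$ a second replica,
\begin{equation}\label{eq:gbar}
\bar g_e:=\E[g_e\mid\cG]=\lambda\,\E\big[\phi(x_u)\otimes\phi(x_v)-\phi(y_u)\otimes\phi(y_v)\,\big|\,\cG\big].
\end{equation}

The first lemma says that a contour is likely only if the exterior, cut off from $A$, would choose the state of $x$.

\begin{lem}\label{lem:surgery}
Uniformly, $\mu(\cO\times\cI)\leq\mu_B(\cO)\,e^{C\delta\lambda^2n}$.
\end{lem}
\begin{proof}
Let $H_\partial=\sum_eH_e$. Then $\mu(\cO\times\cI)=\mu_B(\cO)e^{G_1-G_0}$, where
\[
G_1=\log\int_{\cO\times\cI}e^{H_\partial}\,d\big(\mu_B(\cdot\mid\cO)\otimes\mu_A\big),\qquad
G_0=\log\int e^{H_\partial}\,d(\mu_B\otimes\mu_A).
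\]
As functions of $(g_e)_{e\in\partial A}$, both are convex and $\lambda\sqrt{2n}$-Lipschitz. Let $\E'$ denote the expectation when these tensors are replaced by fresh standard Gaussians.

The difference $G_0-\E'G_0$ is invariant under $O(M)^V$, so it has the same law under $\nu$ as under $\gamma$. By Gaussian concentration, $G_0\geq\E'G_0-C_\eta\lambda n$ uniformly.

For $G_1$, apply (P1) and (P2) conditionally on $\cG$. Since $\rho\geq0$, \eqref{eq:gbar} shows that shifting each $g_e$ by $\bar g_e$ raises $H_\partial(y)$ by at most $\lambda^2\sum_e\rho(x_v,y_v)$. On $\cI$ this is at most $C\delta\lambda^2n$. Hence, uniformly,
\[
G_1\leq\E'G_1+C\delta\lambda^2n+C_\eta\lambda n .
\]

It remains to compare $\E'G_1$ with $\E'G_0$, which we do by interpolation \cite{GT}. Let $H_\partial'$ and $H_\partial''$ be two fresh copies of $H_\partial$, and let
\[
\varphi(t)=\E'\log\int e^{\sqrt t\,H'_\partial(y,\xi)+\sqrt{1-t}\,H''_\partial(\tilde y,\xi)}\,\mu_B(dy\mid\cO)\,\mu_B(d\tilde y)\,\mu_A(d\xi).
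\]
Then $\varphi(0)=\E'G_0$ and $\varphi(1)\geq\E'G_1$. Write $\langle\cdot\rangle_t$ for the average over two samples from the associated Gibbs measure. Integration by parts gives
\[
\varphi'(t)=\frac{\lambda^2}2\sum_e\E'\Big\langle\big(\rho(\tilde y_u^1,\tilde y_u^2)-\rho(y_u^1,y_u^2)\big)\,\rho(\xi_v^1,\xi_v^2)\Big\rangle_t .
\]
We have $\rho(\tilde y^1_u,\tilde y^2_u)\leq q^2+\err(\tilde y^1_u,\tilde y^2_u)$. Let $P$ be the projection orthogonal to $w=w(x_u)$. Then
\[
\rho(y^1_u,y^2_u)=\ip w{\phi(y^1_u)}\ip w{\phi(y_u^2)}+\ip{P\phi(y_u^1)}{P\phi(y_u^2)}.
\]
On $\cO$, the first term is at least $q^2-\err(x_u,y_u^1)-\err(x_u,y^2_u)$. The second term, multiplied by $\rho(\xi_v^1,\xi_v^2)$, has average $|\langle P\phi(y_u)\otimes\phi(\xi_v)\rangle_t|^2\geq0$. Therefore
\[
\varphi(1)-\varphi(0)\leq C\delta\lambda^2n+\frac{\lambda^2}2\int_0^1\E'\Big\langle\sum_e\err(\tilde y^1_u,\tilde y^2_u)\Big\rangle_t\,dt .
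\]
The marginal of $\tilde y$ on the outer endpoints of $\partial A$ satisfies the density bound of Lemma~\ref{lem:local}. Taking $t$ uniform on $[0,1]$, the last integral is at most $2d$ times a conditional expectation of the variable $X$ in that lemma. So it is uniformly at most $C\delta n$. Finally, $C_\eta\lambda\leq\delta\lambda^2$ for $M$ large.
\end{proof}

The second lemma says that the exterior does not choose this state.

\begin{lem}\label{lem:outside}
Uniformly, $\log\mu_B(\cO)\leq-\big(\frac12\bar a^2-\frac14a^2\big)|\partial A|+C\delta\lambda^2n$.
\end{lem}
\begin{proof}
Consider
\[
\Psi_A=\int\exp\Big(\bar a\sum_e\ip{g_e}{w(y_u)\otimes\phi(x_v)}-\tfrac12\bar a^2|\partial A|\Big)\,\mu_B(dy).
\]
This is a test for $A$, since $w(y_u)$ is a unit vector that transforms equivariantly and does not depend on the boundary tensors. Let $\bar w_u$ be the mean of $w(y_u)$ under $\mu_B(\cdot\mid\cO)$. It is $\cG$-measurable, and $\sum_e|\bar w_u-w(x_u)|\leq C\delta n$. Restricting the integral to $\cO$ and using Jensen's inequality, we get
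\begin{equation}\label{eq:jensen}
\log\Psi_A\geq\log\mu_B(\cO)+\bar a\sum_e\ip{g_e}{\bar w_u\otimes\phi(x_v)}-\tfrac12\bar a^2|\partial A| .
\end{equation}

To estimate the sum, write $\bar w_u\otimes\phi(x_v)=q^{-1}\phi(x_u)\otimes\phi(x_v)+\omega_e$. By (P1), uniformly,
\[
\sum_e\ip{g_e}{\phi(x_u)\otimes\phi(x_v)}\geq a|\partial A|-C_\eta n,\qquad
\sum_e\ip{g_e}{\omega_e}\geq\sum_e\ip{\bar g_e}{\omega_e}-C_\eta n,
\]
where for the second bound we condition on $\cG$. By the definition of $\err$, the vector $w(x_u)-q^{-1}\phi(x_u)$ has inner product $q-q^{-1}$ with $\phi(x_u)$ and inner product $0$ with $\phi(y_u)$, both up to $C\err(x_u,y_u)$. So \eqref{eq:gbar} and Lemma~\ref{lem:local} give, uniformly,
\[
\sum_e\ip{\bar g_e}{\omega_e}\geq\lambda(q-q^{-1})|\partial A|-C\delta\lambda n .
\]
By \eqref{eq:a}, the sum in \eqref{eq:jensen} is therefore at least $\bar a|\partial A|-C\delta\lambda n$. Since $0\leq\bar a\leq C\lambda$,
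\[
\log\mu_B(\cO)\leq\log\Psi_A-\tfrac12\bar a^2|\partial A|+C\delta\lambda^2n .
\]
Now apply Theorem~\ref{thm:flux}. Its error term is at most $\delta\lambda^2n$ for $M$ large, because $\lambda^2=\beta^2\kappa^2M$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:peierls}}]
Combine Lemmas~\ref{lem:mean}, \ref{lem:surgery}, and~\ref{lem:outside}, with $\delta$ small, to get $\mu(\cO\times\cI)\leq e^{-c\lambda^2n}$. The term \eqref{eq:defect} is smaller than this when $\kappa$ is small.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}(1)}]
Let $D=\{v:y_v\not\sim x_v\}$. We remove its small components scale by scale. Put $D_1=D$. To obtain $D_{2h}$ from $D_h$, repeatedly choose a component of the current set or of its complement that fits in a cube of side less than $2h$, and move it to the other side.

Moving a component $G$ deletes its edge boundary. It leaves all other boundary edges, and their orientations, unchanged. Also $|G|\leq2h|\partial G|$. So the process terminates, and
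\[
y\in\cY_{D_h},\qquad|D_h\triangle D_{2h}|\leq2h|\partial D_h| .
\]

If $|\partial D_h|\geq2\eta N(h^{-3/2}+L^{-1})$ for some $h\leq L/4$, then $D_h\in\cA(h,n)$ for some $n$ satisfying \eqref{eq:n}. There are $O(\log^2L)$ nonempty families of this kind. By Proposition~\ref{prop:peierls}, with probability tending to $1$, each of them satisfies
\[
\sum_{A\in\cA(h,n)}\mu(\cY_A)\leq e^{C_\eta n-c\lambda^2n}\leq e^{-\eta L^{d-1}}.
\]
So, outside a set of $y$ of measure $e^{-\eta L^{d-1}/2}$, we have $|\partial D_h|<2\eta N(h^{-3/2}+L^{-1})$ for all $h\leq L/4$. Summing over $h$ gives $|D\triangle D_{L/4}|\leq C\eta N$. By isoperimetry, the smaller of $D_{L/4}$ and its complement has size at most $CL|\partial D_{L/4}|\leq C\eta N$. Hence
\begin{equation}\label{eq:dichotomy}
\min(|D|,|D^c|)\leq C\eta N .
\end{equation}

By Lemma~\ref{lem:local} with $W=V$, with probability tending to $1$ we also have $\sum_v\err(x_v,y_v)\leq3\delta N$ outside a set of $y$ of measure $e^{-N}$. Then $R(x,y)$ is within $C\delta$ of $q^p|D^c|/N$. We conclude by taking $\eta$ and $\delta$ small in terms of $\epsilon$.
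\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}(2)}]
Apply the preceding argument with a tolerance $\epsilon'$ much smaller than $\epsilon$. By \eqref{eq:dichotomy} and the transitivity noted in the proof of Lemma~\ref{lem:site}, which applies at all but a small fraction of the sites, $\Pi_k$ is an equivalence relation with probability tending to $1$.

By (P1), the energy $N^{-1}\sum_v\ip{g_v}{x_v^{\otimes p}}$ has variance at most $1/N$ under $\PP$. Multiply it by a bounded function $\Phi$ of $k$ replicas and integrate by parts in the $g_v$. Writing $R_{ij}=R(x^i,x^j)$, we obtain the Ghirlanda--Guerra identity \cite{GG}
\[
\E[\Phi R_{1,k+1}]=\frac1k\,\E\Phi\;\E R_{12}+\frac1k\sum_{l=2}^k\E[\Phi R_{1l}]+o(1)\qquad\text{as }L\to\infty .
\]
Take $\Phi=\mathbf 1\{\Pi_k=P\}$. Up to $O(\epsilon')$, each overlap equals $q^p$ times the indicator that the two replicas are linked, and $\E R_{12}=(1-m)q^p$ by Lemma~\ref{lem:mean}. So the probability that $\Pi_k=P$ and that replica $k+1$ joins a given block of size $j$ is
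\[
\frac{j-m}k\,\PP(\Pi_k=P)+O(\epsilon')+o(1).
\]
This is the recursion that defines $\mathrm{PD}_m$. Induction on $k\leq1/\epsilon$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:states}}]
Take $\epsilon$ small in Theorem~\ref{thm:main}, and let $(g,x^1,x^2)$ be a subsequential local limit as $L\to\infty$. It is stationary on $\Z^d$. Given $g$, the pair $(x^1,x^2)$ satisfies the DLR equations for two uncoupled copies. Given $g$ and the tail field, its law is therefore a product $\Gamma^1\otimes\Gamma^2$ of extremal Gibbs measures \cite[Chapter~7]{Geo}. For a Gibbs measure $\Gamma$, put $\Gamma_v=\int x_v^{\otimes p}\,d\Gamma$. We write $\av$ for the lower limit of averages over centred boxes. For the stationary fields below it is a limit, by the ergodic theorem.

Let $R_\infty=\av\ip{x_v^1}{x_v^2}^p$ and $\bar R=\E R_\infty=\lim\E R$. Since $R_\infty$ is tail measurable, it equals $\av\ip{\Gamma^1_v}{\Gamma^2_v}$. On the torus, $R$ is the average of the overlaps in the translates of a box. Jensen's inequality and Theorem~\ref{thm:main} thus give $\E R_\infty^2\geq\liminf\E R^2>\bar R^2$. So with positive probability $R_\infty>\bar R$, and then $\av|\Gamma_v^i|^2>\bar R$ for some $i$.

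On the other hand, the average of $\ip{g_v}{(x_v^i)^{\otimes p}}$ over a box $\Lambda$ has mean $b(1-\bar R)$ and variance at most $1/|\Lambda|$, by (P3) and (P1). Hence $\av\ip{g_v}{\Gamma^i_v}=b(1-\bar R)$ almost surely. Let $\mathcal E(g)$ be the set of extremal Gibbs measures $\Gamma$ such that
\begin{equation}\label{eq:excess}
\av\Big(\ip{g_v}{\Gamma_v}-b\big(1-|\Gamma_v|^2\big)\Big)>0 .
\end{equation}
We have shown that $\mathcal E(g)$ is nonempty with positive probability. The set of pairs $(g,\Gamma)$ with $\Gamma\in\mathcal E(g)$ is Borel, so $|\mathcal E(g)|$ is universally measurable.

We now vary the disorder locally, as in \cite{AW}. Changing finitely many tensors reweights each extremal Gibbs measure by a bounded local density, and this is a bijection between the two sets of extremal measures. By tail triviality it changes $\Gamma_v$ by $o(1)$ as $|v|\to\infty$, so it preserves \eqref{eq:excess}. By Kolmogorov's zero--one law, $|\mathcal E(g)|$ is almost surely a nonzero constant.

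Suppose that this constant is finite. Under the above bijection, the divergence of $\Gamma_v$ with respect to $g_v$ is $b(1-|\Gamma_v|^2)$. Gaussian integration by parts gives, for every $v$,
\[
\E\sum_{\Gamma\in\mathcal E(g)}\Big(\ip{g_v}{\Gamma_v}-b\big(1-|\Gamma_v|^2\big)\Big)=0 .
\]
Each summand is at least $-|g_v|-b$, and the box averages of this lower bound converge in $L^1$. Fatou's lemma now contradicts \eqref{eq:excess}. Hence $\mathcal E(g)$ is infinite almost surely.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:gap}}]
Take $\epsilon$ small in Theorem~\ref{thm:main}. Given $x$, let $\psi(y)$ equal $0$ when $R(x,y)\leq q^p/3$, equal $1$ when $R(x,y)\geq2q^p/3$, and be linear in $R(x,y)$ in between. By Theorem~\ref{thm:main}(1), $\int|\nabla\psi|^2d\mu\leq Ce^{-cL^{d-1}}$ with probability tending to $1$.

Next, $\operatorname{Var}_\mu\psi\geq\mu(\psi=0)\,\mu(\psi=1)$. By Theorem~\ref{thm:main}(2), each factor is at least $c$ with probability at least $c$. Under $\nu$, the logarithm of each factor is $Cb\sqrt N$-Lipschitz. By (P1), both factors exceed $\exp(-L^{d/2}\log L)$ with probability tending to $1$. Since $d/2<d-1$, the result follows.
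\end{proof}

\appendix
\section{The two-replica bound for one site}\label{app}

For convenience we recall why the strict inequality behind Theorem~\ref{thm:PT} holds. For a step function $\zeta\geq0$ that equals $1$ on some interval $[r,1]$, put $\hat\zeta(t)=\int_t^1\zeta$ and
\[
\mathcal P(\zeta)=\frac12\Big(\beta^2\int_0^1p\,t^{p-1}\zeta(t)\,dt+\int_0^r\frac{dt}{\hat\zeta(t)}+\log(1-r)\Big).
\]
Then $F(\beta)=\mathcal P(\zeta_*)$, where $\zeta_*=m\mathbf 1_{[0,q)}+\mathbf 1_{[q,1]}$. By the optimality condition of \cite{Tal}, the function
\[
G(t)=\beta^2t^p-\int_0^t\frac{t-r}{\hat\zeta_*(r)^2}\,dr
\]
is nonpositive and vanishes at $0$ and $q$. The function $t^{(p-2)/2}\hat\zeta_*(t)$ is strictly log-concave, so $G''$ has at most two zeros in $(0,1)$. Every zero of $G$ is a double zero, so by Rolle's theorem $G<0$ outside $\{0,q\}$.

Fix an overlap $t\in(0,1)$. Apply the two-replica bound of \cite{PT}, in the Crisanti--Sommers form of \cite{Ko}, to the path of $2\times2$ matrices with diagonal entries $r$ and off-diagonal entries $r\wedge t$. Take as weight the function $\frac12\zeta\mathbf 1_{[0,t)}+\zeta\mathbf 1_{[t,1]}$. Whenever this weight is nondecreasing, the constrained free energy is at most $2\mathcal P(\zeta)$. The choice $\zeta=\zeta_*+\tau\mathbf 1_{[0,t)}$ is allowed for small $\tau>0$. It gives the bound $2F(\beta)+\tau G(t)+O(\tau^2)$, which is less than $2F(\beta)$ unless $t=q$. Negative overlaps follow by symmetry, and overlaps near $\pm1$ are excluded by their small volume.

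\end{document}
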